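\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zp}{\mathbb{Z}_{p}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\Kf}{K_{\mathrm{fin}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
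\newcommand{\End}{\mathrm{End}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bz}{\mathbf{z}}

\begin{document}

\title[Hyperbolicity of orthogonal modular varieties]{The Green--Griffiths--Lang conjecture for orthogonal modular varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orthogonal modular variety of sufficiently large dimension $n$
satisfies the conjectures of Green--Griffiths and Lang:
a single divisor contains all entire curves and all subvarieties that are not of general type.
The lattice is arbitrary and no level structure is imposed.
For curves outside this divisor, the Arakelov inequality holds with no term for the singular fibers,
up to a factor $1-O(n^{-1/2})$.
The proof rests on a uniform bound for the total volume of the fixed loci and the cusps,
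obtained from Tamagawa numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The Kodaira dimension of orthogonal modular varieties is by now understood in a wide range.
They are of general type from dimension $109$ on, whatever the lattice (\cite{Ma1}),
and much earlier for particular lattices or groups (\cite{GHS}, \cite{MS}, \cite{HMd}).
Attention has therefore turned to finer questions.
Horinaga and Ma \cite{HM} point to Hodge structures and subvarieties as the next objects of study,
and they construct holomorphic forms of non-top degree for a series of lattices of discriminant $-2$.

For subvarieties, the central problem is the conjecture of Green--Griffiths \cite{GG} and Lang \cite{La}.
It predicts that a variety of general type has a proper closed subset containing
every entire curve and every subvariety not of general type.
In this paper we prove it for all orthogonal modular varieties of large dimension.

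Let $L$ be a lattice of signature $(2, n)$ with $n\geq 3$, and let $\D$ be its Hermitian symmetric domain.
We write $\Or^{+}(L)$ for the group of isometries of $L$ that map $\D$ to itself.
For a subgroup $\Gamma<\Or^{+}(L)$ of finite index we put
\begin{equation*}
X=\Gamma\backslash \D .
\end{equation*}
We denote by $X^{\ast}$ the Baily--Borel compactification of $X$,
and by $\LL$ the ample $\Q$-line bundle of modular forms of weight $1$.

\begin{theorem}\label{thm: main}
There are absolute constants $n_0$ and $C$ with the following property.
Let $L$ be any lattice of signature $(2, n)$ with $n\geq n_0$,
and let $\Gamma<\Or^{+}(L)$ be any subgroup of finite index.
Then there is a divisor $Z\subset X^{\ast}$ such that

(i) every irreducible subvariety of $X^{\ast}$ of positive dimension
that is not contained in $Z$ is of general type;

(ii) $X^{\ast}$ is Kobayashi hyperbolic modulo $Z$, and in particular
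every nonconstant holomorphic map $\C\to X^{\ast}$ has image in $Z$;

(iii) every irreducible curve $Y\not\subset Z$, of geometric genus $g$, satisfies
\begin{equation*}
2g-2 \; \geq \; ( 1- C/\sqrt{n} ) \deg (\LL|_{Y}).
\end{equation*}
Moreover, every smooth projective model of $X$ has big cotangent bundle.
\end{theorem}

The usual Arakelov inequality bounds $\deg(\LL|_Y)$ by $2g-2+s$,
where $s$ is the number of points with nontrivial local monodromy.
Assertion (iii) says that in large dimension the term $s$ can be dropped at almost no cost.
Thus a general Hodge structure of $K3$ type and large rank belongs to no non-isotrivial family
over a rational or elliptic curve, however many singular fibers are allowed.

Some exceptional set is needed in the interior.
For example, the modular variety of $\Or^+(2U\oplus mE_8\oplus A_1)$, $m\geq 2$, one of those studied in \cite{HM},
receives a finite map from the unirational moduli space of $K3$ surfaces of degree $2$.

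Theorem \ref{thm: main} is deduced from the existence of a special cusp form.
We write $\|F\|$ for the pointwise Petersson norm of a modular form $F$, and $\mathbb{H}$ for the upper half plane.

\begin{definition}\label{def: depth}
A cusp form $F$ of weight $k$ for $\Gamma$ has \textit{depth} $M$ if the following holds.
For every $\gamma\in\Gamma$ other than $\pm 1$ and every holomorphic map
$\phi\colon \mathbb{H}\to \D$ with $\phi(w+1)=\gamma\phi(w)$, we have
\begin{equation*}
\|F\|(\phi(w)) = O(|z|^{Mk}) \qquad \textrm{as} \; \; z=\exp(2\pi i w)\to 0.
\end{equation*}
\end{definition}

We call $L$ \textit{reduced} if it is not a proper multiple of another lattice
and the exponent of $L^{\vee}/L$ is square-free.
The orthogonal group of any lattice is contained in that of a reduced lattice (Lemma \ref{lem: reduce}).

\begin{theorem}\label{thm: cusp form}
There is an absolute constant $\varepsilon_0>0$ with the following property.
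Let $L$ be a reduced lattice of signature $(2, n)$, $n\geq 3$.
Let $N=n+2$, and let $d$ be the exponent of $L^{\vee}/L$.
Then $\Or^{+}(L)$ has a nonzero cusp form of depth $M$ for every positive integer
\begin{equation*}
M \; \leq \; \varepsilon_0 \sqrt{N} \, d^{1/(7N)}.
\end{equation*}
\end{theorem}

Since the bound grows with both $N$ and $d$, we also obtain a statement in all dimensions at once.

\begin{corollary}\label{cor: finite}
Up to scaling, only finitely many rational quadratic spaces of signature $(2, n)$, with $n\geq 3$ arbitrary,
give rise to a modular variety that has no divisor $Z$ satisfying (i) and (ii).
\end{corollary}

These results are unconditional.
The constants are effective, but the value of $n_0$ produced by our estimates is enormous and we have not computed it.
The divisor $Z$ is not explicit.

Hyperbolicity of locally symmetric varieties is well understood once a sufficiently high level structure is imposed,
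by the work of Nadel \cite{Na}, Rousseau \cite{Ro} and Brunebarbe \cite{Br}.
Without level, the fixed points of $\Gamma$ are a serious obstruction, and the quotient may even be rational.
Rousseau--Touzet \cite{RT} and Cadorel--Rousseau--Taji \cite{CRT} overcame this
for all but finitely many Hilbert modular varieties of each dimension, where the fixed points are isolated.
General criteria for singular quotients are given in \cite{CRT} and \cite{CDG}.
In the orthogonal case, Ma \cite{Ma2} gave a criterion aimed at Lang's conjecture,
which asks for a modular form whose reflective, cusp and elliptic slopes are all small.
We know of no result in the literature that proves the conjecture for the full orthogonal group of a unimodular lattice,
or of a lattice of \cite{HM}, in any dimension.

The passage from Theorem \ref{thm: cusp form} to Theorem \ref{thm: main} follows the method of these papers:
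one multiplies the invariant metric by a small power of $\|F\|$.
The new point is the existence of $F$.
As in Tai \cite{Tai}, Gritsenko--Hulek--Sankaran \cite{GHS} and Ma \cite{Ma1},
we compare the dimension of the space of cusp forms with the number of vanishing conditions.
For the Kodaira dimension, the only fixed loci that matter in large dimension are the mirrors of reflections.
A curve, however, can pass through any fixed locus,
and it can enter the boundary with a monodromy whose semisimple part does not preserve $L$.
All these loci have to be counted, uniformly in $L$ and $n$.

We do this by writing their total volume as a product of orbital integrals.
For a class of elements $\sigma$ of finite order, of dimension $\delta$ and with $\sigma-1$ of rank $r$,
the real place contributes about $N^{-\delta/2}$.
The finite places together contribute at most $C^{rN}$.
Since $\delta$ is comparable to $rN$, the real place wins.
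The same mechanism underlies Bannai's theorem \cite{Ba} that definite unimodular lattices of large rank
with nontrivial automorphisms have negligible mass.
At the prime $2$ and the prime dividing the order of $\sigma$,
we replace the computation of local densities by a $p$-adic Crofton inequality in the spirit of Oesterl\'e \cite{Oe}.

The plan is the following.
In \S \ref{sec: hyperbolic} we derive hyperbolicity from a cusp form of depth at least $2$.
In \S \ref{sec: criterion} we give linear conditions that guarantee a prescribed depth,
and in \S \ref{sec: count} we bound their number by certain volumes.
In \S \ref{sec: lattice} we pass to reduced lattices and estimate the volume attached to the cusps.
The fixed loci are treated in \S \ref{sec: fixed}.
The proofs of the results above are completed in \S \ref{sec: construct}.
The Crofton inequality is proved in Appendix \ref{sec: Crofton}.

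All lattices are integral and nondegenerate, but need not be even.
We write $V=L\otimes\Q$, $L_p=L\otimes \Zp$ and $N=n+2$.
The letter $C$ denotes a positive \textit{absolute} constant, which may change from line to line.
Constants implied by $O(\cdot)$ and $o(\cdot)$ may depend on all the data other than the variable tending to its limit.

\section{Hyperbolicity and deep cusp forms}\label{sec: hyperbolic}

The aim of this section is to reduce Theorem \ref{thm: main} to a statement about cusp forms.

\begin{proposition}\label{prop: hyperbolic}
Suppose that $\Gamma$ has a nonzero cusp form $F$ of depth $M\geq 2$, and let $Z\subset X^{\ast}$ be its zero locus.
Then (i) and (ii) of Theorem \ref{thm: main} hold,
and every smooth projective model of $X$ has big cotangent bundle.
Every irreducible curve $Y\not\subset Z$ of geometric genus $g$ satisfies
$2g-2\geq (1-1/M)\deg(\LL|_Y)$.
\end{proposition}

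\subsection{The invariant metric}\label{ssec: metric}

The domain $\D$ is one of the two components of the set of $[\omega]\in\mathbb{P}(V_{\C})$
with $(\omega, \omega)=0$ and $(\omega, \bar{\omega})>0$.
A modular form of weight $k$ is a $\Gamma$-invariant holomorphic function $F$ on the affine cone over $\D$
which is homogeneous of degree $-k$.
Its norm is $\|F\|=|F(\omega)|(\omega, \bar{\omega})^{k/2}$.
This is bounded if $F$ lies in the space $S_k(\Gamma)$ of cusp forms.

We put $dd^c=\frac{i}{2\pi}\partial\bar{\partial}$ and use the K\"ahler form
\begin{equation*}
\eta=-dd^c\log (\omega, \bar{\omega}),
\end{equation*}
which is the Chern form of $\LL$.
Distances and volumes refer to $\eta$.
Away from the zeros of $F$ we have $dd^c\log\|F\|^2=-k\eta$.

The holomorphic bisectional curvature of $\eta$ is nonpositive and bounded independently of $n$.
The holomorphic sectional curvature is largest on the diagonal of a totally geodesic $\mathbb{H}\times\mathbb{H}$,
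whose canonical bundle is $\LL$.
Curvature decreases on submanifolds.
Hence, if $f$ is a generically immersive holomorphic map from an open subset of $\C^{\ell}$ to $\D$,
and $h$ is the density of $f^{\ast}\eta^{\ell}$, then $\log h$ is plurisubharmonic and
\begin{equation}\label{eqn: Ricci}
dd^c\log h \; \geq \; f^{\ast}\eta .
\end{equation}

\subsection{Extension across divisors}

Let $F$ be as in Proposition \ref{prop: hyperbolic}, of weight $k$, and normalized by $\sup\|F\|=1$.
Definition \ref{def: depth}, applied to constant maps,
shows that $F$ vanishes at every point with nontrivial stabilizer in $\Gamma/\pm1$.
So $\D\to X$ is an unramified covering over $X^{\circ}=X^{\ast}\setminus Z$.
Let $\Delta$ be the unit disc and $\Delta^{\ast}=\Delta\setminus\{0\}$.

\begin{lemma}\label{lem: local}
Let $f\colon \Delta^{\ast}\times\Delta^{\ell-1}\to X^{\circ}$ be holomorphic.
Then either $f$ comes from a holomorphic map $\Delta^{\ell}\to\D$,
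or for each fixed $(z_2, \dots, z_{\ell})$ we have, as $z_1\to0$,
\begin{equation*}
\|F\|\circ f=O(|z_1|^{Mk}), \qquad \|\partial_1 f\|=o(|z_1|^{-1}), \qquad \|\partial_i f\|=O(1) \quad (i>1).
\end{equation*}
\end{lemma}

\begin{proof}
If the monodromy of $f$ is $\pm 1$, then $f$ lifts to $\D$.
Since $\D$ is isomorphic to the unit ball of a norm on $\C^n$,
the lift extends over $\Delta^{\ell}$ by the Riemann extension theorem and the maximum principle.
Otherwise the first estimate holds by the definition of depth.
The other two follow from the Ahlfors--Schwarz lemma on the coordinate discs.
\end{proof}

\begin{proof}[(Proof of Proposition \ref{prop: hyperbolic})]
Put $\rho=\|F\|^{2/(Mk)}\leq 1$.
With $f$ and $h$ as in \eqref{eqn: Ricci}, we have over $X^{\circ}$
\begin{equation}\label{eqn: twisted}
dd^c\log(\rho h) \; \geq \; (1-1/M) f^{\ast}\eta .
\end{equation}

Let $Y$ be a resolution of an $\ell$-dimensional subvariety not contained in $Z$,
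and let $Y^{\circ}$ be the preimage of $X^{\circ}$.
The functions $\log(\rho h)$ are the local weights of a singular metric on $K_{Y^{\circ}}$,
and they are plurisubharmonic.
Near a smooth point of a divisor $\{z_1=0\}$ in $Y\setminus Y^{\circ}$,
they are bounded above on each punctured $z_1$-disc by Lemma \ref{lem: local}.
By the maximum principle the bound is locally uniform.
So they extend plurisubharmonically in codimension $1$, and then over all of $Y$.
Thus $c_1(K_Y)$ contains a closed positive current which dominates $(1-1/M)\eta$ on $Y^{\circ}$.
By \cite{Bo} Theorem 1.2, the volume of $K_Y$ is at least $(1-1/M)^{\ell}\int_{Y^{\circ}}\eta^{\ell}>0$.
This proves (i).
For $\ell=1$ it is the stated inequality, because $\int_{Y^{\circ}}\eta=\deg(\LL|_Y)$.

Next let $f\colon\Delta\to X^{\ast}$ be nonconstant with image not contained in $Z$.
By Lemma \ref{lem: local}, $\rho h$ extends continuously by $0$ over the discrete set $f^{-1}(Z)$.
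By \eqref{eqn: twisted} we have $dd^c\log(\rho h)\geq \frac{1}{2}f^{\ast}(\rho\eta)$ elsewhere.
The Ahlfors--Schwarz lemma then bounds $f^{\ast}(\rho\eta)$ by a fixed multiple of the Poincar\'e metric.
Since $\rho\eta$ is a Hermitian metric on $X^{\circ}$,
a point of $X^{\circ}$ has positive Kobayashi distance in $X^{\ast}$ from every other point.
This is (ii).

Finally, $Q=(d\omega, d\omega)$ is an invariant section of $\Sym^2\Omega_{\D}^1\otimes\LL^{-2}$, of constant norm
(cf.~\cite{Ma2}).
For $F'\in S_{jk}(\Gamma)$, the product $F^jF'Q^{jk}$ is a symmetric differential of degree $2jk$ on $X^{\circ}$.
In the second case of Lemma \ref{lem: local}, its coefficients are $O(|z_1|^{Mjk-2jk})$ on each $z_1$-disc.
As $M\geq2$, it extends holomorphically over any smooth projective model of $X$.
For suitable $j$ the forms $F'$ define a birational map,
so $\Sym^{2jk}\Omega^1$ contains a big line bundle as a subsheaf.
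Hence the cotangent bundle is big.
\end{proof}

\section{Cusps and fixed loci}\label{sec: criterion}

From now on we take $\Gamma=\Or^{+}(L)$.
We shall define a length $|\alpha|$ for the Fourier indices at each $0$-dimensional cusp (\S \ref{ssec: 0-cusp}),
and a set $\Sigma$ of rational isometries of finite order, each with a rank $r(\sigma)$ (\S \ref{ssec: Sigma}).
We write $\D^{\sigma}$ for the fixed locus of $\sigma$.
The outcome of this section is the following criterion.

\begin{proposition}\label{prop: criterion}
Let $M$ be a positive integer.
A cusp form $F\in S_k(\Gamma)$ has depth $M$ provided that

(A) at every $0$-dimensional cusp, its Fourier coefficients with $|\alpha|\leq 3Mk$ are zero;

(B) for every $\sigma\in\Sigma$, it vanishes along $\D^{\sigma}$ to order greater than $2\cdot 9^{r(\sigma)}Mk$.
\end{proposition}

In \S \ref{ssec: 0-cusp} and \S \ref{ssec: 1-cusp} we assume that $F$ satisfies (A), and we put $T=3M$.

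\subsection{Zero-dimensional cusps}\label{ssec: 0-cusp}

Let $I\subset V$ be an isotropic line and $e$ a generator of $I\cap L$.
We define $d_I>0$ by $(e, L)=d_I\Z$.
Choose an isotropic $e'\in V$ with $(e, e')=1$.
We equip $W=\{e, e'\}^{\perp}$ with the rescaled form
\begin{equation*}
\langle \: , \: \rangle = d_I \cdot (\: , \: ),
\end{equation*}
and write $|y|=\langle y, y\rangle^{1/2}$ when $\langle y, y\rangle\geq0$.
The map $\bz\mapsto e'+\bz-\frac{1}{2}(\bz, \bz)e$ identifies $\D$ with the set of $\bz=x+iy\in W_{\C}$
with $y$ in a component $\mathcal{C}$ of the positive cone.
We define a function $t_I$ on $\D$ by
\begin{equation}\label{eqn: tI}
t_I=|y|, \qquad \textrm{that is,} \qquad t_I^2=\frac{d_I \, (\omega, \bar{\omega})}{2|(\omega, e)|^2}.
\end{equation}

Translation by $b\in W$ is given by $\exp(\nu_b)$, where $\nu_b(v)=(v, e)b-(v, b)e$.
Let $\Lambda$ be the lattice of those $b$ with $\exp(\nu_b)\in\Gamma$.
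Since $(\exp(\nu_b)-1)^2$ sends $v$ to $-(b, b)(v, e)e$, we have $\langle b, b\rangle\in\Z$ for $b\in\Lambda$.
Hence
\begin{equation}\label{eqn: b long}
|b|\geq 1 \qquad \textrm{for} \; \; b\in\Lambda\cap\mathcal{C}.
\end{equation}
The Fourier expansion of $F$ at $I$ is
\begin{equation*}
F(\bz)=\sum_{\alpha\in\Lambda^{\vee}\cap\mathcal{C}}\hat{F}(\alpha)\exp(2\pi i\langle\alpha, \bz\rangle).
\end{equation*}
This explains (A), which does not depend on the choice of $e$ and $e'$.

\begin{lemma}\label{lem: decay I}
Let $F'$ be a subseries of this expansion such that $\|F'\|$ is bounded. Then
\begin{equation*}
\|F'\| \; \leq \; \bigl( 2\exp(-\pi T t_I) \bigr)^k \sup\|F'\| .
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\bz=x+iy$.
Every index occurring in $F'$ satisfies $\langle\alpha, y\rangle\geq|\alpha||y|\geq Tk|y|$.
So the function $F'(x+wy)\exp(-2\pi i Tk|y|w)$ is bounded on $\im w\geq 1/2$,
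and its value at $w=i$ is bounded by its supremum on $\im w=1/2$.
Since $\|F'\|$ is a constant multiple of $|y|^k|F'|$, the assertion follows.
\end{proof}

\subsection{One-dimensional cusps}\label{ssec: 1-cusp}

We show that (A) already forces high vanishing at the $1$-dimensional cusps.
Let $\exp(\nu)\in\Gamma$ be a translation, at some $0$-dimensional cusp,
by a nonzero vector on the boundary of $\mathcal{C}$.
The image of $\nu$ is an isotropic plane $J$.
For any basis $e_1, e_2$ of $J\cap L$ we have
\begin{equation*}
\nu(v)=\pm\lambda\bigl((v, e_1)e_2-(v, e_2)e_1\bigr),
\end{equation*}
with $\lambda>0$ independent of the basis.
Since $\nu=\exp(\nu)-1$ preserves $L$, we have $\lambda d_I\geq1$ for every rational line $I\subset J$.

Let $A(\omega)$ be the covolume of the lattice $(\omega, J\cap L)\subset\C$.
For $w\in\C$, the vector $\omega_w=\exp(w\nu)\omega$ satisfies $A(\omega_w)=A(\omega)$ and
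\begin{equation*}
(\omega_w, \bar{\omega}_w)=(\omega, \bar{\omega})+4\lambda A(\omega)\im w .
\end{equation*}
We put $t_{\nu}=(\omega, \bar{\omega})/(4\lambda A(\omega))$.
Then $[\omega_w]\in\D$ for $\im w>-t_{\nu}(\omega)$, and $t_{\nu}(\omega_w)=t_{\nu}(\omega)+\im w$.

\begin{lemma}\label{lem: decay J}
We have $\|F\|\leq (2\exp(-\pi T t_{\nu}))^k\sup\|F\|$.
\end{lemma}

\begin{proof}
Write $F(\omega_w)=\sum_{j\geq1}F_j(\omega)\exp(2\pi i jw)$.
Each $F_j$ is an average of translates of $F$ against a character, so $\|F_j\|$ is bounded.
It is also a subseries of the Fourier expansion at every line $I\subset J$.

Suppose that $j\leq Tk$.
On each half plane $\{[\omega_w]\}$, the norm $\|F_j\|$ is proportional to $t_{\nu}^{k/2}\exp(-2\pi jt_{\nu})$.
It is therefore maximal where $t_{\nu}=k/(4\pi j)\geq 1/(4\pi T)$.
At such a point $[\omega]$, Hermite's inequality gives a primitive $e\in J\cap L$ with $|(\omega, e)|^2\leq 2A(\omega)$.
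For $I=\Q e$, it follows from \eqref{eqn: tI} and $\lambda d_I\geq1$ that $t_I^2\geq t_{\nu}$.
So Lemma \ref{lem: decay I} gives
\begin{equation*}
\sup\|F_j\| \; \leq \; \bigl(2\exp(-\sqrt{\pi T}/2)\bigr)^k\sup\|F_j\| .
\end{equation*}
As $T\geq3$, this forces $F_j=0$.

Thus only the terms with $j>Tk$ occur.
We conclude as in Lemma \ref{lem: decay I}, comparing $w=0$ with the line $\im w=-t_{\nu}(\omega)/2$.
\end{proof}

\subsection{Elements of finite order}\label{ssec: Sigma}

Let $m$ be $4$ or an odd prime, and let $\sigma\in\Or(V)$ satisfy $\sigma^m=1$.
We have an orthogonal decomposition
\begin{equation*}
V=V_{+}\oplus V_{-}\oplus V_0,
\end{equation*}
where $\sigma=\pm1$ on $V_{\pm}$ and the eigenvalues on $V_0$ are primitive $m$-th roots of unity.
Let $a_+, a_-, a_0$ be the dimensions.
We call $(m, a_+, a_-, a_0)$ the \textit{type} of $\sigma$ and put
\begin{equation*}
r(\sigma)=\mathrm{rank}(\sigma-1)=a_-+a_0 .
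\end{equation*}
We say that $\sigma$ is \textit{elementary} if $\sigma\ne1$ and $a_+\geq a_-$.

\begin{definition}
The set $\Sigma$ consists of the elementary $\sigma$ that fix a point of $\D$ and
satisfy $\sigma\exp(\nu)\in\Or(L)$ for some nilpotent $\nu\in\mathfrak{so}(V)$ of rank at most $2$ commuting with $\sigma$.
\end{definition}

Let $\sigma\in\Sigma$ and $\gamma=\sigma\exp(\nu)$.
The endomorphism $\xi=\gamma^m-1=\exp(m\nu)-1$ of $L$ has rank at most $2$, and $\xi^3=0$.
So
\begin{equation}\label{eqn: denominator}
\sigma=\gamma(1+\xi)^{-1/m}=\gamma+\frac{1}{2m^2}\, \gamma\, \xi\bigl((m+1)\xi-2m\bigr).
\end{equation}
In particular the elements of $\Sigma$ have bounded denominators.
They lie in finitely many closed conjugacy classes over $\C$,
so they form finitely many $\Gamma$-conjugacy classes by \cite{BH} Theorem 6.9.

\begin{lemma}\label{lem: order}
Let $s\in\Or(V)$ be of finite order, $s\ne\pm1$.
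Then some element $\sigma=\pm s^j$ is elementary and satisfies $\ord(s)\leq 9^{r(\sigma)}$.
\end{lemma}

\begin{proof}
Let $p^a$ be the largest prime power dividing $\ord(s)$.
If $p^a=2$, then $s$ is an involution and we take $\sigma=\pm s$.
Otherwise put $m=p$ if $p$ is odd and $m=4$ if $p=2$.
Take $\sigma=s^{\ord(s)/m}$, changing its sign if $a_+<a_-$.
At least $\varphi(p^a)\geq p^a/2$ eigenvalues of $s$ have order divisible by $p^a$,
and each of them contributes to $V_0$.
Hence $p^a\leq 2r(\sigma)$, and $\ord(s)$ divides the least common multiple of $1, 2, \dots, 2r(\sigma)$.
This number is less than $3^{2r(\sigma)}$ by \cite{Ha}.
\end{proof}

\begin{proof}[(Proof of Proposition \ref{prop: criterion})]
Let $\phi$ and $\gamma$ be as in Definition \ref{def: depth}.
They define a polarized variation of Hodge structure on $\Delta^{\ast}$ with Hodge numbers $(1, n, 1)$.
We use the following results of Schmid (\cite{Sc} (4.5), (4.9) and (6.16)).
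We have $\gamma=s\exp(\nu)$ with $s$ of finite order and $\nu$ nilpotent, commuting with $s$.
There is a point $x_0$ of the compact dual of $\D$, fixed by $s$, and a constant $\kappa$,
such that for large $\im w$ the point $\exp(w\nu)x_0$ lies in $\D$ and
\begin{equation}\label{eqn: Schmid}
\mathrm{dist}(\phi(w), \, \exp(w\nu)x_0) \; \leq \; (\im w)^{\kappa}|z|^{1/\ord(s)} .
\end{equation}
Since $h^{2,0}=1$, a nonzero $\nu$ has either two Jordan blocks of size $2$ or one of size $3$, the others being trivial.
So it has rank $2$, and $\nu=\nu_b$ for some $0$-dimensional cusp $I$.
The vector $b$ lies in the closure of $\mathcal{C}$ because $\exp(w\nu)x_0\in\D$.

Suppose first that $s\ne\pm1$, and take $\sigma=\pm s^j$ as in Lemma \ref{lem: order}.
It fixes $\exp(w\nu)x_0$, and $\sigma\exp(j\nu)=\pm\gamma^j$. So $\sigma\in\Sigma$.
Since $\|F\|$ is bounded and $\D$ is homogeneous, (B) and the Schwarz lemma give
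\begin{equation*}
\|F\|(x)=O\bigl(\mathrm{dist}(x, \D^{\sigma})^{2\,\ord(s)Mk}\bigr)
\end{equation*}
uniformly in $x\in\D$.
Together with \eqref{eqn: Schmid}, this shows $\|F\|(\phi(w))=O(|z|^{Mk})$.

If $s=\pm1$, we may replace $\gamma$ by $\pm\gamma$ and assume $\gamma=\exp(\nu_b)$ with $b\ne0$.
Let $t=t_I$ if $b\in\mathcal{C}$, and $t=t_{\nu}$ otherwise.
In both cases $t(\exp(w\nu)x_0)\geq\im w-O(1)$;
in the first case this uses \eqref{eqn: b long} and the reverse triangle inequality.
The function $\log t$ is Lipschitz on $\D$,
because a real parabolic subgroup acts transitively on $\D$ and changes it only by constants.
So \eqref{eqn: Schmid} gives $t(\phi(w))\geq(1-o(1))\im w$.
As $\pi T>2\pi M$, Lemma \ref{lem: decay I} or Lemma \ref{lem: decay J} gives $\|F\|(\phi(w))=O(|z|^{Mk})$.
\end{proof}

\section{Counting the conditions}\label{sec: count}

Here we bound the number of linear conditions in (A) and (B).
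The weight $k$ is even and tends to infinity.
By Hirzebruch--Mumford proportionality (\cite{Mu}, \cite{GHS}) we have
\begin{equation}\label{eqn: HM}
\dim S_k(\Gamma)=\vol(X)k^n+o(k^n).
\end{equation}

We put
\begin{equation*}
v_{\mathrm{cusp}}=\sum_{I}\vol(\Gamma_I\backslash\{t_I\geq1\})=\int_X\#\{ \, I \mid t_I(x)\geq1 \, \} \, d\vol(x),
\end{equation*}
where the sum runs over the isotropic lines modulo $\Gamma$, and $\Gamma_I$ is the stabilizer.
For $\sigma\in\Sigma$, the locus $\D^{\sigma}$ is a totally geodesic Hermitian symmetric subdomain.
Let $c(\sigma)$ be its codimension and $\Gamma_{\sigma}$ the centralizer of $\sigma$ in $\Gamma$.
We choose a neat normal subgroup $\Gamma'\lhd\Gamma_{\sigma}$ of finite index and put
\begin{equation*}
v(\sigma)=\frac{\vol(\Gamma'\backslash\D^{\sigma})}{[\Gamma_{\sigma}:\pm\Gamma']},
\end{equation*}
where a point has volume $1$.

\begin{proposition}\label{prop: count}
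Let $T$ be a positive integer.

(1) The cusp forms whose Fourier coefficients with $|\alpha|\leq Tk$ vanish at all $0$-dimensional cusps
have codimension at most $(2\pi T)^nv_{\mathrm{cusp}}k^n+o(k^n)$ in $S_k(\Gamma)$.

(2) The cusp forms vanishing along $\D^{\sigma}$ to order greater than $Tk$ have codimension at most
\begin{equation*}
(CT)^n\frac{v(\sigma)}{c(\sigma)!}k^n+o(k^n).
\end{equation*}
\end{proposition}

\begin{proof}
(1) Fix $I$.
The group $\Gamma_I/\pm1$ acts on the tube domain by affine maps, with translation lattice $\Lambda$.
The linear parts form an arithmetic group $\bar{\Gamma}$ acting on $\mathcal{C}$.
Whether $\hat{F}(\alpha)$ vanishes depends only on the $\bar{\Gamma}$-orbit of $\alpha$.
By reduction theory (\cite{AMRT} Chapter II), $\bar{\Gamma}$ has a fundamental domain $\Pi$
which is a finite union of rational simplicial cones.
We claim that the number of $\alpha\in\Lambda^{\vee}\cap\Pi$ with $0<|\alpha|\leq R$ is
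\begin{equation}\label{eqn: lattice points}
\mathrm{covol}(\Lambda)\cdot\mathrm{Leb}(\Pi\cap\{|\alpha|\leq1\})\cdot R^n+o(R^n),
\end{equation}
where Lebesgue measure is normalized by $\langle \: , \: \rangle$.

Only the unbounded part of the region needs an argument.
Write $\alpha=\sum x_iv_i$ in one of the simplicial cones; we have $\langle v_i, v_j\rangle>0$ for $i\ne j$.
If $x_1\geq BR$ with $B$ a large constant, then $v_1$ is isotropic.
So $(x_2, \dots, x_n)$ is nonzero and of size $O(R^2/x_1)$.
The number of such points is $O(\sum_{x_1\geq BR}(R^2/x_1)^{n-1})=O(B^{2-n}R^n)$.
As $n\geq3$, letting $B\to\infty$ proves the claim.

The volume form of $\eta$ is $(2\pi)^{-n}|y|^{-2n}dx\,dy$, and the inversion $y\mapsto y/|y|^2$ has Jacobian $|y|^{-2n}$.
So the main term of \eqref{eqn: lattice points} is equal to $(2\pi R)^n\vol(\Gamma_I\backslash\{t_I\geq1\})$.
We take $R=Tk$ and sum over $I$.

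(2) Put $c=c(\sigma)$, and let $\mathcal{N}$ be the conormal bundle of $\D^{\sigma}$.
Let $Y$ be a smooth projective toroidal compactification of $\Gamma'\backslash\D^{\sigma}$ on which $\Gamma_{\sigma}$ acts.
We extend $\LL$ and $\mathcal{N}$ to $Y$ as in \cite{Mu}.
If a cusp form vanishes to order at least $j$ along $\D^{\sigma}$,
its $j$-th Taylor coefficient is a $\Gamma_{\sigma}$-invariant section of $\LL^k\otimes\Sym^j\mathcal{N}$.
It has bounded norm by the Cauchy estimates, so it extends over $Y$.
Hence the codimension is at most the dimension of the $\Gamma_{\sigma}$-invariant part of
\begin{equation*}
\bigoplus_{j=0}^{Tk}H^0(Y, \LL^k\otimes\Sym^j\mathcal{N})=H^0(P, \mathcal{A}^k).
\end{equation*}
Here $P$ is the bundle of rank $1$ quotients of $\mathcal{O}\oplus\mathcal{N}$, which has dimension $n$,
and $\mathcal{A}=\LL\otimes\mathcal{O}_P(T)$.

The bundle $\mathcal{N}$ is an orthogonal holomorphic summand of $\Omega^1_{\D}|_{\D^{\sigma}}$.
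By \S \ref{ssec: metric}, its curvature lies between $0$ and $C\eta$ in the sense of Griffiths.
So the Chern form $\theta$ of $\mathcal{A}$ is the sum of $T$ times the Fubini--Study form of the fibers
and a horizontal form lying between $0$ and $CT\eta$.
The metrics have logarithmic growth at the boundary.
Hence $\theta$ extends to a positive current in $c_1(\mathcal{A})$ with zero Lelong numbers,
and $\mathcal{A}$ is nef by \cite{De}.
By \cite{Mu} Theorems 1.4 and 3.1, Chern numbers on $Y$ are computed by the Chern forms of these metrics. Thus
\begin{equation*}
\frac{(\mathcal{A}^n)}{n!}=\int\frac{\theta^n}{n!} \; \leq \; \frac{T^c}{c!}\,(CT)^{n-c}\,\vol(\Gamma'\backslash\D^{\sigma}).
\end{equation*}
The finite group $\Gamma_{\sigma}/\pm\Gamma'$ acts faithfully on $P$,
because an isometry of $\D$ is determined by its $1$-jet at a point.
The assertion follows from asymptotic Riemann--Roch for nef line bundles, applied on the quotient of $P$.
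\end{proof}

\section{Reduced lattices}\label{sec: lattice}

We now normalize the lattice, fix Haar measures, and bound the contribution of the cusps.

\begin{proposition}\label{prop: cusp volume}
If $L$ is reduced and $L^{\vee}/L$ has exponent $d$, then
\begin{equation*}
v_{\mathrm{cusp}} \; \leq \; C^NN^{-N/2}d^{-1/4}\,\vol(X).
\end{equation*}
\end{proposition}

\subsection{Reduction}

The following reduction is classical and goes back to Watson; see also \cite{Ma1}.

\begin{lemma}\label{lem: reduce}
For every lattice $L$ there is an $\Or(L)$-invariant lattice in $V$ which becomes reduced after scaling the form.
\end{lemma}

\begin{proof}
If $p^2$ divides the exponent, replace $L$ by $L+(pL^{\vee}\cap p^{-1}L)$.
This changes a Jordan constituent of $L_p$ of scale $p^j$, $j\geq2$, into one of scale $p^{j-2}$, and changes nothing else.
After finitely many steps the exponent is square-free.
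Then divide the form by the greatest common divisor of its values.
\end{proof}

In the rest of \S \ref{sec: lattice} and in \S \ref{sec: fixed}, we assume that $L$ is reduced, with exponent $d$.
For $p\mid d$ we then have $L_p=L_0\oplus L_1(p)$, with $L_0$ and $L_1$ unimodular of ranks $N_0, N_1>0$.

Let $G=\SO(V)$, $K_p=\SO(L_p)$ and $\Kf=\prod_pK_p$.
Since $N\geq5$, every $L_p$ has a Jordan constituent of rank at least $3$.
So the spinor norms of $K_p$ contain all units (\cite{OM} 92:5 and 93:20), and strong approximation gives
\begin{equation}\label{eqn: class number}
G(\Af)=G(\Q)\Kf .
\end{equation}

\subsection{Measures}\label{ssec: measure}

A nondegenerate quadratic space over $\Q_v$ has a natural Haar measure.
It gives volume $|\det(\textrm{Gram matrix})|_v^{1/2}$ to the lattice spanned by a basis,
or to the parallelepiped if $v=\infty$.
For a reductive subgroup $H\subset G$, we apply this to the form $\mathrm{tr}_V(xy)$ on its Lie algebra.
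We obtain a Haar measure $\mu_v$ on $H(\Q_v)$.

Suppose that $H$ is connected and has no nontrivial rational character.
By the product formula, $\mu=\prod_v\mu_v$ is the Tamagawa measure of $H$.
Here and below, products over primes are taken in increasing order.
Anisotropic $\SO_2$, the groups $\SO_j$ with $j\geq3$, and unitary groups all have Tamagawa number $2$ (\cite{We1}).
We put
\begin{equation*}
\cov(H)=\mu_{\infty}\bigl((H(\Q)\cap\SO(L))\backslash H(\R)\bigr).
\end{equation*}
By \eqref{eqn: class number} we have
\begin{equation}\label{eqn: Tamagawa G}
\cov(G)\cdot\mu(\Kf)=2 .
\end{equation}

\subsection{Volume of the cusps}

\begin{proof}[(Proof of Proposition \ref{prop: cusp volume})]
For $a\mid d$, let $L^{(a)}$ be $L\cap aL^{\vee}$ with the form $a^{-1}(\: , \: )$.
This is a reduced lattice with the same orthogonal group; the ranks $N_0$ and $N_1$ are interchanged at the primes $p\mid a$.
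The generator $e$ of $I\cap L$ lies in $L^{(a)}$ for $a=d_I$.
By \eqref{eqn: tI}, we have $t_I(x)\geq1$ if and only if the projection of $e$ to the positive plane of $x$
has norm at most $1$ for the form of $L^{(a)}$.

By \eqref{eqn: class number} and Siegel's formula for isotropic vectors (\cite{We1}, \cite{We2}), valid for $N\geq5$,
the mean value over $X$ of the number of nonzero isotropic vectors of $L^{(a)}$ with this property is $\prod_v\beta_v$.
Here $\beta_v$ is the volume of the corresponding subset of the isotropic cone for the measure $|de/d(e, e)|$.
The factor $\beta_{\infty}$ is $\pi$ times the volume of the unit ball of $\R^n$, so $\beta_{\infty}\leq C^NN^{-N/2}$.
With $\psi$ the standard character of $\Qp$, and with the form and measure of $L^{(a)}$, we have
\begin{equation*}
\beta_p=\int_{\Qp}\int_{L^{(a)}_p}\psi(t(e, e)) \, de \, dt .
\end{equation*}
For $t\in\Zp$ the inner integral is the volume of $L^{(a)}_p$.
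This is $1$ if $p\nmid d$, and at most $p^{-1/2}$ if $p\mid d$.
For other $t$, the square of its absolute value is at most the product of the volumes of
$L^{(a)}_p$ and $(2t)^{-1}(L_p^{(a)})^{\vee}$, which is $|2t|_p^{-N}$.
So these $t$ contribute at most $2|2|_p^{-N/2}p^{-3/2}$.
Summing over $a$, we obtain
\begin{equation*}
\frac{v_{\mathrm{cusp}}}{\vol(X)} \; \leq \; C^NN^{-N/2}\prod_{p\mid d}6p^{-1/2} \; \leq \; C^NN^{-N/2}d^{-1/4}. \qedhere
\end{equation*}
\end{proof}

\section{Volume of the fixed loci}\label{sec: fixed}

This section contains the main estimate.
We fix a type $(m, a_+, a_-, a_0)$ of elementary elements and put $r=a_-+a_0$.
Note that $m\leq4r$.
Let $\mathcal{O}\subset\Or(V)$ be the variety of elements satisfying $\sigma^m=1$
and having the characteristic polynomial of this type.
It is a single conjugacy class over $\C$.
We denote its dimension by $\delta$.

\begin{proposition}\label{prop: fixed volume}
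Summing over the $\Gamma$-conjugacy classes in $\Sigma$ of the given type, we have
\begin{equation*}
\sum_{\sigma}\frac{v(\sigma)}{c(\sigma)!} \; \leq \; C^{rN}N^{-\delta/2}d^{-1/7}\,\vol(X).
\end{equation*}
\end{proposition}

For $\sigma\in\Sigma$, the space $V_0$ is Hermitian over the $m$-th cyclotomic field,
and the connected centralizer of $\sigma$ is the $\Q$-group
\begin{equation*}
H=H_{\sigma}=\SO(V_+)\times\SO(V_-)\times\mathrm{U}(V_0).
\end{equation*}
Since $\sigma$ fixes a point of $\D$, each of $V_{\pm}$ has signature $(2, \ast)$ or $(0, \ast)$.
Hence $H$ has no nontrivial rational character, and its Tamagawa number is at most $8$.
We also find that
\begin{equation}\label{eqn: delta}
\delta=a_+r+a_-a_0+\frac{a_0(a_0-1)}{2}-\frac{a_0^2}{2\varphi(m)} \; \leq \; rN .
\end{equation}

\subsection{The real place}

\begin{lemma}\label{lem: real}
We have
\begin{equation*}
\frac{v(\sigma)}{c(\sigma)!\,\vol(X)} \; \leq \; C^{rN}N^{-\delta/2}\,\frac{\cov(H_{\sigma})}{\cov(G)} .
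\end{equation*}
\end{lemma}

\begin{proof}
The identity components of $G(\R)$ and $H(\R)$ act transitively on $\D$ and $\D^{\sigma}$.
Let $K_G\simeq\SO(2)\times\SO(n)$ and $K_H$ be their stabilizers of a point of $\D^{\sigma}$.
The metric on $\D$ given by the trace form is a multiple of $\eta$ by a factor independent of $n$.
The intersection of $\Gamma_{\sigma}$ and $H(\Q)\cap\SO(L)$ has absolutely bounded index in both groups, and likewise for $G$.
So
\begin{equation*}
\frac{v(\sigma)}{\vol(X)} \; \leq \; C^N\,\frac{\mu_{\infty}(K_G)}{\mu_{\infty}(K_H)}\cdot\frac{\cov(H)}{\cov(G)} .
\end{equation*}

The group $K_H$ is a product of compact special orthogonal and unitary groups.
We compute both volumes by the fibrations $\SO(j)\to S^{j-1}$ and $\mathrm{U}(j)\to S^{2j-1}$.
If $r<n$, both groups contain $\SO(n-r)$, whose volume cancels.
In every case at most $Cr$ spheres remain, each of dimension less than $N$.
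A sphere of dimension $j<N$ contributes a factor between $C^{-N}N^{-j/2}$ and $C^NN^{-j/2}$, by Stirling's formula.
Since $\dim K_G-\dim K_H=\delta-2c(\sigma)$, we obtain
\begin{equation*}
\mu_{\infty}(K_G)/\mu_{\infty}(K_H) \; \leq \; C^{rN}N^{c(\sigma)-\delta/2}.
\end{equation*}
It remains to note that $N^{c}/c!\leq\exp(N)$.
\end{proof}

\subsection{Orbital integrals}

Put $q=2m^2$ and $E=\End(L_p)$.
We define a compact open subset $B_p\subset\mathcal{O}(\Qp)$, stable under conjugation by $K_p$, as follows.
If $p\nmid2m$, it is $\mathcal{O}(\Qp)\cap\Or(L_p)$.
If $p\mid2m$, it consists of the points of the form $x+q^{-1}y$ with $x, y\in E$ and $\mathrm{rank}(y)\leq2$.
By \eqref{eqn: denominator}, the elements of $\Sigma$ of our type lie in every $B_p$.
For such an element $\sigma$ we put
\begin{equation*}
\Omega_p=\{ \, g\in G(\Qp) \mid g^{-1}\sigma g\in B_p \, \}, \qquad O_p(\sigma)=\mu_p(H(\Qp)\backslash\Omega_p).
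\end{equation*}

At any point $\sigma\in\mathcal{O}(\Qp)$, let $\mathfrak{m}$ be the image of $1-\mathrm{Ad}(\sigma)$ on the Lie algebra of $G$.
It is the orthogonal complement of the Lie algebra of the centralizer.
We identify it with the tangent space $T_{\sigma}\mathcal{O}$ by $x\mapsto x\sigma-\sigma x$.
This defines an invariant measure on $\mathcal{O}(\Qp)$, again denoted by $\mu_p$.

\begin{lemma}\label{lem: unfold}
With the sum as in Proposition \ref{prop: fixed volume}, we have
\begin{equation*}
\sum_{\sigma}\frac{\cov(H_{\sigma})}{\cov(G)} \; \leq \;
Cm\prod_{p\mid2md}4\mu_p(B_p)\cdot\max_{\sigma}\prod_{p\nmid2md}O_p(\sigma).
\end{equation*}
\end{lemma}

\begin{proof}
At the cost of a factor $2$, we may sum over $\SO(L)$-conjugacy classes.
Fix $\sigma$ and let $\Omega=G(\Af)\cap\prod_p\Omega_p$.
By \eqref{eqn: class number}, this is a disjoint union of double cosets $H(\Q)g_i\Kf$ with $g_i\in G(\Q)$.
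An element of $\Sigma$ that is $G(\Q)$-conjugate to $\sigma$ is $\SO(L)$-conjugate to one of the elements $\sigma_i=g_i^{-1}\sigma g_i$.
Computing the volume of $H(\Q)\backslash(H(\R)\times\Omega)$ in two ways, we obtain
\begin{equation*}
\mu(\Kf)\sum_i\cov(H_{\sigma_i})=\mu(H(\Q)\backslash H(\A))\prod_pO_p(\sigma).
\end{equation*}
By \eqref{eqn: Tamagawa G}, the $G(\Q)$-class of $\sigma$ therefore contributes at most $4\prod_pO_p(\sigma)$.

An $\Or(V)$-class contains at most two $G(\Q)$-classes.
It is determined by the isometry classes of $V_+$, $V_-$ and $V_0$,
hence by its localizations, by the Hasse principle for quadratic and Hermitian forms.
At the real place there are at most $m$ possibilities,
according to the eigenvalue of $\sigma$ on a line $[\omega]\in\D^{\sigma}$.
At $p\nmid2md$ the three spaces contain unimodular lattices, so the local class is determined by $\det V_-$.
This square class is represented by a positive or negative divisor of $2md$,
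so it takes at most $2\prod_{p\mid2md}2$ values.
Finally, the map $H(\Qp)\backslash G(\Qp)\to\mathcal{O}(\Qp)$ is locally measure-preserving and at most two-to-one.
So for $p\mid 2md$, the integral $O_p(\sigma)$ is at most twice the measure of the part of $B_p$ lying in the local class of $\sigma$.
Summing over all possibilities gives the assertion.
\end{proof}

\subsection{The finite places}

We distinguish three kinds of primes.

\begin{lemma}\label{lem: good}
We have $\prod_{p\nmid2md}O_p(\sigma)\leq C^{rN}d^{r/20}$.
\end{lemma}

\begin{proof}
Let $p\nmid2md$.
If $g\in\Omega_p$, then $gL_p$ is unimodular and $\sigma$-stable.
It is thus a sum of unimodular lattices in the three summands of $V\otimes\Qp$, and $H(\Qp)$ acts transitively on such sums.
Hence $\Omega_p=H(\Qp)K_p$ and
\begin{equation*}
O_p(\sigma)=\frac{|G(\mathbb{F}_p)|\,p^{-\dim G}}{|H(\mathbb{F}_p)|\,p^{-\dim H}} .
\end{equation*}
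We insert the orders of the finite classical groups.
The Euler factors at $s\geq2$ have product at most $C^m$.
Those at $s=1$ come from the center of $\mathrm{U}(V_0)$ and from the factors $\SO_2$.
Their product is a product of at most $m$ values $L(1, \chi)$, with $\chi$ a nonprincipal Dirichlet character modulo $8md$.
Each satisfies $|L(1, \chi)|\leq2+\log(8md)\leq C(md)^{1/80}$.
Since $m\leq4r\leq 4N$, the assertion follows.
\end{proof}

\begin{lemma}\label{lem: tame}
If $p\mid d$ and $p\nmid2m$, then $\mu_p(B_p)\leq C^rp^{-r/4}$.
\end{lemma}

\begin{proof}
Consider the quadratic spaces $\bar{L}_0=L_p/pL_p^{\vee}$ and $\bar{L}_1=L_p^{\vee}/L_p$ over $\mathbb{F}_p$.
The kernel $K^+$ of $\Or(L_p)\to\Or(\bar{L}_0)\times\Or(\bar{L}_1)$ is a pro-$p$ group.
By the Schur--Zassenhaus theorem, two elements of $B_p$ with the same image are $K^+$-conjugate.

Let $\sigma\in B_p$ have image $\bar{\sigma}$.
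Let $\bar{\delta}$ be the dimension of the conjugacy class of $\bar{\sigma}$,
and let $u$ be the rank of $\bar{\sigma}-1$ on $\bar{L}_0\otimes\bar{L}_1$.
As $p\nmid m$, we may choose the splitting $L_p=L_0\oplus L_1(p)$ to be $\sigma$-stable.
The Cayley transform identifies $K^+$ with the Lie lattice
\begin{equation*}
p\,\mathfrak{so}(L_0) \; \oplus \; p\,\mathfrak{so}(L_1) \; \oplus \; (L_0\otimes L_1(p)).
\end{equation*}
It preserves measures and commutes with conjugation by $\sigma$,
so it does the same for the centralizer of $\sigma$ and the fixed sublattice.
The trace form is $p^2$ times a unimodular form on the first two summands, and $p$ times a unimodular form on the third.
Hence the $K^+$-orbit of $\sigma$ has measure $p^{-\bar{\delta}-u/2}$.

We claim that $u\geq r/2$.
The number $u$ counts the pairs of distinct eigenvalues, one on $\bar{L}_0$ and one on $\bar{L}_1$.
If the two spaces have no eigenvalue in common, then $u=N_0N_1\geq N-1$.
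If $\zeta$ is a common eigenvalue, then $u$ is at least $N$ minus the total multiplicity of $\zeta$.
This multiplicity is $N-r$ for $\zeta=1$, and at most $N/2$ otherwise.
The claim follows.

There are at most $2^r$ ways to distribute the eigenvalues between $\bar{L}_0$ and $\bar{L}_1$,
and each gives at most $4$ conjugacy classes of $\bar{\sigma}$.
The centralizer of $\bar{\sigma}$ is a product of at most $r+4$ finite classical groups,
each of order at least half of $p$ raised to its dimension over $\mathbb{F}_p$.
So each class has at most $C^rp^{\bar{\delta}}$ elements.
Adding up the measures of the $K^+$-orbits proves the lemma.
\end{proof}

\begin{lemma}\label{lem: wild}
If $p\mid2m$, then $\mu_p(B_p)\leq C^{rN}$.
\end{lemma}

\begin{proof}
Let $\mu'$ be the measure on $\mathcal{O}(\Qp)$ for which the lattices $T_{\sigma}\mathcal{O}\cap E$ have volume $1$.
We first show that
\begin{equation}\label{eqn: compare}
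\mu_p\leq2^{\delta}q^{2N}\mu' \qquad \textrm{on} \; B_p .
\end{equation}
The ratio $\mu_p/\mu'$ at $\sigma$ is the volume of $\{x\in\mathfrak{m}\mid x\sigma-\sigma x\in E\}$.
This lattice is mapped by $1-\mathrm{Ad}(\sigma)$ onto $\mathfrak{m}\cap E\sigma^{-1}$.
The determinant of $1-\mathrm{Ad}(\sigma)$ on $\mathfrak{m}$ is a nonzero rational integer of size at most $2^{\delta}$,
so its $p$-adic absolute value is at least $2^{-\delta}$.
The lattice $\mathfrak{m}\cap E$ has volume at most $1$, because the trace form is integral on it.
Since $\det\sigma=\pm1$ and $\sigma\in B_p$, we have
\begin{equation*}
[E\sigma^{-1}:E\sigma^{-1}\cap E]=[E:E\cap E\sigma]=[E\sigma:E\cap E\sigma]\leq q^{2N}.
\end{equation*}
This proves \eqref{eqn: compare}.

Next we bound the number of isolated points in a fiber of a linear map $\mathcal{O}\to\A^{\delta}$.
Over an algebraic closure, the points of $\mathcal{O}$ are the endomorphisms
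\begin{equation*}
1+\sum_{i=1}^r(\zeta_i-1)(\:\cdot\:, v_{i^{\ast}})v_i .
\end{equation*}
Here $\zeta_1, \dots, \zeta_r$ are the eigenvalues other than $1$,
$i\mapsto i^{\ast}$ is a fixed involution with $\zeta_{i^{\ast}}=\zeta_i^{-1}$,
and $v_1, \dots, v_r$ are arbitrary vectors with $(v_i, v_j)=1$ for $j=i^{\ast}$ and $(v_i, v_j)=0$ otherwise.
In terms of the $v_i$, a fiber is defined by $r(r+1)/2+\delta\leq2rN$ equations of degree at most $2$.
By B\'ezout's inequality (\cite{Fu} Example 12.3.1), their zero set has at most $4^{rN}$ irreducible components.
So the fiber has at most $4^{rN}$ isolated points.

By Lemma \ref{lem: Crofton}, each coset of $E$ meets $\mathcal{O}(\Qp)$ in a set of $\mu'$-measure at most $4^{rN+1}$.
An element of $E$ of rank at most $2$ is the product of an $N\times2$ matrix and a $2\times N$ matrix over $\Zp$.
So $B_p$ lies in at most $q^{4N}$ cosets of $E$.
Therefore $\mu_p(B_p)\leq2^{\delta}q^{6N}4^{rN+1}$.
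Since $\delta\leq rN$ and $q\leq32r^2$, this is at most $C^{rN}$.
\end{proof}

\begin{proof}[(Proof of Proposition \ref{prop: fixed volume})]
We substitute these three estimates into Lemma \ref{lem: unfold}.
The primes dividing $2m$ are at most two in number and contribute $C^{rN}$.
By Lemma \ref{lem: tame}, the other primes dividing $d$ contribute at most
\begin{equation*}
\Bigl( \, \prod_{p\mid d, \; p\nmid2m}Cp^{-1/4}\Bigr)^r \; \leq \; C^r(d/2m)^{-r/5},
\end{equation*}
because $Cp^{-1/4}\leq p^{-1/5}$ for all but an absolutely bounded number of primes.
With Lemma \ref{lem: good}, this gives
\begin{equation*}
\sum_{\sigma}\cov(H_{\sigma})/\cov(G) \; \leq \; C^{rN}d^{-3r/20} \; \leq \; C^{rN}d^{-1/7}.
\end{equation*}
The proposition now follows from Lemma \ref{lem: real}.
\end{proof}

\section{Construction of the cusp forms}\label{sec: construct}

It remains to add up the contributions of all types.
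The reflections are the elements with $r=1$, and for them $\delta=N-1$.
The other classes are substantially larger.

\begin{lemma}\label{lem: delta}
If $N\geq20$ and $r\geq2$, then $\delta\geq N+rN/10$.
\end{lemma}

\begin{proof}
By \eqref{eqn: delta} we have $\delta\geq a_+r+a_-a_0+a_0(a_0-2)/4$.
As $a_0$ is even, this gives $\delta\geq r(N-r)$.
As $a_+\geq a_-$, it also gives $\delta\geq r(N-2)/4$.
If $r\leq8$, the first bound shows $\delta-N\geq r(N/2-8)\geq rN/10$.
If $r>8$, the second shows $\delta-N\geq r(N/8-1/2)\geq rN/10$.
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm: cusp form})]
We apply Proposition \ref{prop: count} (1) with $T=3M$, and (2) with $T=2\cdot9^{r}M$.
By Propositions \ref{prop: cusp volume} and \ref{prop: fixed volume},
the cusp forms satisfying (A) and (B) have codimension at most $\Theta\,\vol(X)k^n+o(k^n)$ in $S_k(\Gamma)$, where
\begin{equation*}
\Theta=M^Nd^{-1/7}\Bigl(C^NN^{-N/2}+\sum_{\mathrm{types}}C^{rN}N^{-\delta/2}\Bigr).
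\end{equation*}
There are at most $Cr^2$ types with a given $r$.
The reflections contribute at most $C^NN^{-N/2}$ to the sum.
For $N\geq20$, Lemma \ref{lem: delta} bounds the contribution of the other types by
\begin{equation*}
N^{-N/2}\sum_{r=2}^N(CN^{-1/20})^{rN}.
\end{equation*}
The last sum tends to $0$ as $N\to\infty$, so it is bounded by an absolute constant.
The values $N<20$ can be absorbed into the constant as well.
Hence there is an absolute constant $C_0$ such that
\begin{equation*}
\Theta \; \leq \; (C_0M/\sqrt{N})^Nd^{-1/7}
\end{equation*}
for all $N\geq5$.
Put $\varepsilon_0=1/(2C_0)$.
If $M\leq\varepsilon_0\sqrt{N}d^{1/(7N)}$, then $\Theta<1$.
By \eqref{eqn: HM}, for large even $k$ there is a nonzero cusp form satisfying (A) and (B).
It has depth $M$ by Proposition \ref{prop: criterion}.
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm: main} and Corollary \ref{cor: finite})]
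Let $L$ and $\Gamma$ be arbitrary.
By Lemma \ref{lem: reduce}, $\Gamma$ is a subgroup of finite index of $\Or^+(L')$ for a reduced lattice $L'$ in a multiple of $V$.
A cusp form of depth $M$ for $\Or^+(L')$ is also one for $\Gamma$.

Choose $n_0\geq 3$ with $\varepsilon_0\sqrt{n_0}\geq2$.
For $n\geq n_0$, Theorem \ref{thm: cusp form} gives a nonzero cusp form of depth $M=\lfloor\varepsilon_0\sqrt{n}\rfloor\geq2$.
Since $1/M\leq 2/(\varepsilon_0\sqrt{n})$, Theorem \ref{thm: main} follows from Proposition \ref{prop: hyperbolic}.

For any $n\geq3$, a cusp form of depth $2$ exists unless $\varepsilon_0\sqrt{N}d^{1/(7N)}<2$, where $d$ is the exponent for $L'$.
This leaves finitely many pairs $(N, d)$.
For each of them there are finitely many lattices $L'$, because $|\det L'|\leq d^N$.
This proves Corollary \ref{cor: finite}.
\end{proof}

\appendix

\section{A $p$-adic Crofton inequality}\label{sec: Crofton}

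We prove here the volume bound used in Lemma \ref{lem: wild}.
Bounds of this kind are due to Oesterl\'e \cite{Oe}; the following version has a short direct proof.

Let $E$ be a free $\Zp$-module of finite rank,
and let $\mathcal{O}\subset E\otimes\Qp$ be a smooth closed subvariety of pure dimension $\delta$.
Let $\mu'$ be the measure on $\mathcal{O}(\Qp)$ for which every tangent lattice $T_x\mathcal{O}\cap E$ has volume $1$.

\begin{lemma}\label{lem: Crofton}
Suppose that every fiber of every linear map $\mathcal{O}\to\A^{\delta}$ has at most $D$ isolated points.
Then the intersection $S$ of $\mathcal{O}(\Qp)$ with any coset of $E$ satisfies $\mu'(S)\leq4D$.
\end{lemma}

\begin{proof}
For $\pi\in\mathrm{Hom}(E, \Zp^{\delta})$, let $S_{\pi}$ be the set of $x\in S$
such that $\pi$ maps $T_x\mathcal{O}\cap E$ isomorphically onto $\Zp^{\delta}$.
On $S_{\pi}$ the map $\pi$ is locally measure-preserving, and its image lies in one coset of $\Zp^{\delta}$.
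Each point of $S_{\pi}$ is isolated in its fiber.
Hence $\mu'(S_{\pi})\leq D$.

Now let $\pi$ be distributed according to Haar measure.
For fixed $x$, the lattice $T_x\mathcal{O}\cap E$ is a direct summand of $E$.
So $x$ belongs to $S_{\pi}$ with probability $\prod_{j=1}^{\delta}(1-p^{-j})>1/4$.
Averaging over $\pi$ gives $\mu'(S)/4\leq D$.
\end{proof}

\end{document}
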